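\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Smith theory and closed Reeb orbits in $T^*S^n$]{Smith theory and the multiplicity of closed Reeb orbits in $T^*S^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
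\keywords{Closed Reeb orbits, dynamical convexity, Smith inequality, symplectic homology}
\subjclass[2020]{37J46, 37J55, 53D40}

\begin{document}

\begin{abstract}
We derive exact Morse relations for dynamically convex Reeb flows with finitely many simple closed orbits on fiberwise star-shaped hypersurfaces in $T^*S^n$, $n\ge4$.

It follows that every dynamically convex hypersurface of this kind has at least $n-1$ simple closed orbits, with no non-degeneracy assumption. The previous bound was $\lfloor\frac{n+1}2\rfloor$ and the conjectured one is $2\lfloor\frac{n+1}2\rfloor$. There are at least $n$ orbits unless the flow has both an orbit of mean index $n-1$ and a degenerate elliptic orbit. The conjectured bound holds if every degenerate orbit has lower index at least $n+1$ and irrational mean index.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and main results}
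Let $M$ be a smooth closed fiberwise star-shaped hypersurface in $T^*S^n$ which encloses the zero section. The Liouville form restricts to a contact form $\alpha$ on $M$. We denote by $r$ the number of simple closed orbits of its Reeb flow, counted by their images. If $M$ is the unit cotangent bundle of a Finsler metric, then $r$ is the number of prime closed geodesics. The Katok--Ziller metrics have $r=2\lfloor\frac{n+1}2\rfloor$ \cite{Z83}, and this value is conjectured to be the minimum over all $M$.

The case $n=2$ is understood \cite{BL10,CHHL}. In higher dimensions, the known bounds that grow with $n$ need some control of the indices. For Finsler metrics this control comes from curvature. Wang found $\lfloor\frac{n+1}2\rfloor$ prime closed geodesics under a pinching condition, and Duan and Xie found $n$ under a stronger one; see \cite[Section~1.1]{DQX26} for references and \cite{DD26} for recent work.

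For Reeb flows the usual hypothesis is \emph{dynamical convexity}: the lower Conley--Zehnder index satisfies $\mu_-(\gamma)\ge n-1$ for all closed orbits $\gamma$. Under this hypothesis, Abreu and Macarini proved the conjecture for non-degenerate $\alpha$ \cite{AM17}. For possibly degenerate $\alpha$, Ginzburg and G\"urel proved $r\ge\lfloor\frac n2\rfloor-1$ \cite{GG20}. Duan, Qi and Xie raised this to $r\ge\lfloor\frac{n+1}2\rfloor$ by means of an endpoint property of local homology \cite{DQX26}.

The same factor of two was lost for star-shaped hypersurfaces in $\mathbb R^{2n}$ until \c{C}ineli, Ginzburg and G\"urel recovered it with the Smith inequality \cite{CGG24}. They show that the filtered symplectic homology is one-dimensional when the flow is dynamically convex and has finitely many simple closed orbits. In $T^*S^n$ there are two further difficulties. The filtered homology has unbounded dimension, and the index bound is $n-1$ instead of $n+1$, so the index intervals of consecutive iterates overlap. Our first theorem is a substitute for one-dimensionality, and it leads to the bound $r\ge n-1$.

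Write $\A(\gamma)$ for the action and $\hat\mu(\gamma)$ for the mean index of a closed orbit. Encode its local equivariant symplectic homology by
\[
E(\gamma)=\sum_j\dim\SH^{S^1}_j(\gamma;\Q)\,x^j .
\]
The orbits with a given ratio $\rho(\gamma)=\hat\mu(\gamma)/\A(\gamma)$ form a \emph{family}, which we label by this ratio. Let $\J$ be the set of positive integers if $n$ is odd, and of positive odd integers if $n$ is even. Laurent polynomials are compared coefficient by coefficient.

\begin{thm}\label{thm:morse}
Let $n\ge4$, and suppose that $\alpha$ is dynamically convex and $r<\infty$. There is a family $\rho_*$ with the following property. Put $A_*=(n-1)/\rho_*$. For each family $\rho$ and $a,t>0$ define
\begin{align*}
D^\rho_a&=\sum_{\rho(\gamma)=\rho,\ \A(\gamma)=a}E(\gamma)\ -\
\begin{cases}x^{j(n-1)}&\text{if }\rho=\rho_*,\ a=jA_*,\ j\in\J,\\0&\text{otherwise,}\end{cases}\\
P^\rho_t&=(x^{-1}-x)\sum_{a>t}D^\rho_a .
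\end{align*}
Then:
\begin{itemize}
\item[(i)] $P^\rho_t$ is a Laurent polynomial with non-negative coefficients, and its exponents lie in $[\rho t-n,\rho t+n]$;
\item[(ii)] $x^{-1}D^\rho_a\le P^\rho_{a-}$, where $P^\rho_{a-}$ is the value of $P_t^\rho$ just below $a$;
\item[(iii)] $\sum_\rho P^\rho_t(-1)=(-1)^n$.
\end{itemize}
\end{thm}

\begin{rem}\label{rem:particles}
By definition, $P^\rho_{a+}=P^\rho_{a-}+(x-x^{-1})D^\rho_a$. We regard a monomial $x^d$ of $P^\rho_t$ as a \emph{particle} of degree $d$. The number of particles is then constant. At the level $a$, each monomial $x^y$ of $D^\rho_a$ moves one particle forward from $y-1$ to $y+1$. A term $-x^y$ moves one particle backward from $y+1$ to $y-1$. By (i) and (ii), no particle moves twice at the same level.
\end{rem}

A closed orbit is \emph{degenerate} if its linearized return map has the eigenvalue $1$, and \emph{elliptic} if all eigenvalues have modulus one. Closed orbits need not be simple in the statements below.

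\begin{thm}\label{thm:mult}
Let $n\ge4$ and let $\alpha$ be dynamically convex. Then $M$ carries at least $n-1$ simple closed Reeb orbits. It carries at least $n$ of them unless it has both
\begin{itemize}
\item[(a)] a closed orbit $\gamma$ with $\mu_-(\gamma)=\hat\mu(\gamma)=n-1$, and
\item[(b)] a degenerate elliptic closed orbit.
\end{itemize}
\end{thm}

\begin{rem}
(i) This improves the bound of \cite{DQX26} for every $n\ge4$. For $n=3$ that bound already equals $n-1$.

(ii) For even $n$, the conjecture for dynamically convex forms follows whenever (a) or (b) is absent. Dynamical convexity alone does not keep the mean indices above $n-1$, and the possible presence of (a) is a main difficulty of the proof.
\end{rem}

The conjectured bound holds in both parities if two special kinds of degeneracy are excluded. The next theorem extends the non-degenerate result of \cite{AM17} for $n\ge4$.

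\begin{thm}\label{thm:sharp}
Let $n\ge4$ and let $\alpha$ be dynamically convex. Suppose that every degenerate closed orbit $\gamma$ has $\mu_-(\gamma)\ge n+1$ and $\hat\mu(\gamma)\notin\Q$. Then $M$ carries at least $2\lfloor\frac{n+1}2\rfloor$ simple closed Reeb orbits.
\end{thm}

We do not prove the conjecture for all dynamically convex forms. The unconditional bound falls short by one for even $n$ and by two for odd $n$. The Katok--Ziller metrics on $S^{2l}$ indicate the obstacle. Their normalized periods are $1/(1\pm a_i)$, $1\le i\le l$. As $a_l\to1$, one orbit escapes to infinity. The formal limit of the other $n-1$ orbits is still dynamically convex, and it contains orbits of both types (a) and (b). Our homological arguments do not rule out such a configuration.

\subsection{Outline of the proofs}
For Theorem~\ref{thm:morse} we work over $\F_p$ with $p$ large. We sharpen the Smith inequality of Seidel and Shelukhin--Zhao \cite{S15,SZ21} by passing to the homology of the BV operator. This cancels nearly all classes that come from the loop space of $S^n$. What remains is bounded, by a theorem of Shelukhin and Zhang \cite{SZh26}, and does not decrease when the action is multiplied by $p$. It is therefore constant on long intervals, where the Smith inequality becomes an equality. The equality case gives the theorem. The idea of combining the Smith inequality with index recurrence is due to \cite{CGG24}.

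For Theorems~\ref{thm:mult} and~\ref{thm:sharp} we follow the particles through a common index jump, during which each simple orbit can advance a given particle by at most one step. The endpoint property of \cite{DQX26} supplies further orbits. One configuration with $n-2$ orbits survives this count. We exclude it using the class of the constant loops modulo $p$.

Theorem~\ref{thm:morse} is proved in Section~\ref{sec:morse}, and the other two theorems in Section~\ref{sec:mult}. From now on $n\ge4$, the form $\alpha$ is dynamically convex, and its simple closed orbits are $\gamma_1,\dots,\gamma_r$, with actions $A_1,\dots,A_r$.

\section{Local homology}

\subsection{Conley--Zehnder indices}
We use the conventions of \cite{DQX26}, with trivializations induced by capping disks in the domain $W$ bounded by $M$. Thus $\hat\mu(\gamma^k)=k\hat\mu(\gamma)$ and
\begin{equation}\label{eq:dev}
\hat\mu(\gamma)-(n-1)\le\mu_-(\gamma)\le\mu_+(\gamma)\le\hat\mu(\gamma)+(n-1).
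\end{equation}
Here $n-1$ may be replaced by half the number of eigenvalues of modulus one \cite{L02}. In particular, $\gamma$ is elliptic if $\mu_+(\gamma)>\hat\mu(\gamma)+n-2$. Dynamical convexity implies $\hat\mu(\gamma)>0$; see \cite[Claim~1]{DQX26}.

Let $\varphi_i$ be the return map of $\gamma_i$. Fix an even integer $L$ divisible by the order of every root of unity that is an eigenvalue of some $d\varphi_i$.

\subsection{Local homology of iterates}
For a graded vector space $V$ put $\ch V=\sum_j\dim V_j\,x^j$. Denote by $\SH(\gamma;\K)$ the non-equivariant local symplectic homology over a field $\K$, and by $\Delta$ the BV operator, which has degree one.

\begin{pro}\label{pro:local}
Let $\gamma=\gamma_i^k$.
\begin{itemize}
\item[(i)] $\SH(\gamma;\K)$ is supported in $[\mu_-(\gamma),\mu_+(\gamma)+1]$ and has Euler characteristic zero. Its dimension is bounded independently of $k$.
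\item[(ii)] If $k\ne0$ in $\K$, then $\SH^{S^1}(\gamma;\K)\cong\HF(\varphi_i^k;\K)^{\Z_k}$. This group is supported in $[\mu_-(\gamma),\mu_+(\gamma)]$, and the local Gysin sequence splits into short exact sequences. Hence $\ker\Delta=\operatorname{im}\Delta$ on $\SH(\gamma;\K)$, and $\ch(\operatorname{im}\Delta)=x\ch\SH^{S^1}(\gamma;\K)$.
\item[(iii)] \textup{(Endpoint property.)} If $E(\gamma)$ contains $x^e$ with $e=\mu_-(\gamma)$ or $e=\mu_+(\gamma)$, then $E(\gamma)=x^e$.
\end{itemize}
\end{pro}

For (i) and (ii) see \cite{GG10,M12,F20} and \cite[Section~2]{CGG24}. Part (iii) is \cite[Theorem~1.1]{DQX26}. We also need a Gromoll--Meyer periodicity statement, whose analogue for discrete action functions is in \cite{HHM19}.

\begin{lem}\label{lem:per}
There is $p_0$ with the following property. Let $\K=\Q$, or $\K=\F_p$ with $p>p_0$ and $p\nmid k$. Then $x^{-\mu_-(\gamma_i^k)}\ch\SH^{S^1}(\gamma_i^k;\K)$ depends only on $i$ and $\gcd(k,L)$.
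\end{lem}

\begin{proof}
Put $\varphi=\varphi_i$, $d=\gcd(k,L)$ and
\[
\Psi_k(z_1,\dots,z_k)=(\varphi z_k,\varphi z_1,\dots,\varphi z_{k-1}).
\]
Then $\HF(\varphi^k)\cong\HF(\Psi_k)$, and $\Z_k$ acts through the cyclic permutation $\zeta$ of the factors. Choose a $\zeta$-invariant Lagrangian complement to the diagonal and to the graph of $d\Psi_k$. It defines an invariant generating function $F$. By \cite[Section~2.3]{DQX26}, $\HF(\Psi_k)$ graded from $\mu_-$ is the local Morse homology of $-F$ graded from the Morse index. The two $\Z_k$-actions agree up to a sign character coming from the orientations.

Since $\ker(d\varphi^k-I)=\ker(d\varphi^d-I)$, the kernel of the Hessian of $F$ lies in $\operatorname{Fix}(\zeta^d)$. On this subspace $F$ generates $\Psi_d$. The equivariant splitting lemma therefore gives
\[
\HF_{\mu_-(\gamma_i^k)+*}(\varphi^k)\cong\HF_{\mu_-(\gamma_i^d)+*}(\varphi^d)\otimes\chi ,
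\]
where $\Z_k$ acts on the first factor on the right through $\Z_d$, and $\chi$ is a sign character.

The character $\chi$ is unchanged by small perturbations of $\varphi$, so we may compute it when $\varphi^k$ is non-degenerate. By the rule for good and bad orbits, its value on the generator is then $(-1)^{\mu(\varphi^k)-\mu(\varphi^d)}$. This equals $1$, because $k$ and $d$ have the same parity.

Finally, there are finitely many groups $\HF(\varphi_i^d;\Z)$ with $d\mid L$, and they are finitely generated. For large $p$ their invariants have the same dimensions over $\F_p$ as over $\Q$.
\end{proof}

\section{Filtered symplectic homology}

\subsection{Definition and computation}
In this section the coefficients are $\F_p$, with $p$ an odd prime. Let $V^{(a,b)}$ be the symplectic homology of $W$ in the action window $(a,b)$, and put $V^t=V^{(-\infty,t)}$. The operator $\Delta$ commutes, up to sign, with the maps in the long exact sequences of action windows.

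If $0<a<b$ and $(a,b)$ contains a single action value, then $V^{(a,b)}$ is the sum of the corresponding local groups. For small $t>0$ we have $V^t\cong H_*(S^n)$. By Proposition~\ref{pro:local}(i), the Euler characteristic of $V^t$ is $1+(-1)^n$ for all $t>0$.

The BV algebra $V^\infty$ is the homology of the free loop space $\Lambda S^n$ \cite{V96,A15}. By \cite{CJY04,Me09} it has a basis consisting of the point class $e_0$ and classes $e_j,\hat e_j$, $j\in\J$, with
\[
\deg e_j=j(n-1),\qquad \deg\hat e_j=j(n-1)+1,\qquad \Delta e_j=\pm j\hat e_j,\qquad \Delta e_0=0 .
\]
The unit is $\hat e_1$. Up to sign, multiplication by $\Theta=\hat e_3$ raises the subscript $j\in\J$ by two. If $n$ is odd, then $e_0\hat e_{j+1}=\pm e_j$.

Let $K^t$ and $I^t$ be the kernel and the image of $V^t\to V^\infty$, and put $f(t)=\dim K^t$. The following is \cite[Theorem~B(i)]{SZh26}. It applies because there are finitely many simple orbits and their mean indices are non-zero.

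\begin{pro}\label{pro:bars}
There is a constant $C$ such that every finite bar of the persistence module $V^t$ has length at most $C$.
\end{pro}

By this and Proposition~\ref{pro:local}(i), the function $f$ is bounded.

Let $c(v)=\inf\{t>0: v\in I^t\}$. Then $c(vw)\le c(v)+c(w)$, $c(\Delta v)\le c(v)$ and $c(e_0)=0$. If $c(v)>0$, then $v$ is \emph{carried} by an orbit of action $c(v)$ whose local homology is non-zero in degree $\deg v$. The next lemma is a form of the resonance theorem of Hingston and Rademacher \cite{HR13}.

\begin{lem}\label{lem:res}
There is a family $\rho_*$, possibly depending on $p$, which contains the carriers of $e_j$ and $\hat e_j$ for all large $j$. Put $A_*=(n-1)/\rho_*$ and let $j'$ be the successor of $j$ in $\J$. For large $j$, both $c(e_j)$ and $c(\hat e_j)$ lie within $2A_*$ of $jA_*$, and
\[
c(e_j)\le(j+1)A_*,\qquad c(e_j)\le c(\hat e_{j'}).
\]
If there is only one family, these estimates hold for all $j\in\J$.
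\end{lem}

\begin{proof}
By subadditivity, $c(\Theta^k)/2k$ has a limit $A_*$. We also have
\[
c(\Theta^kv)\le c(\Theta^k)+c(v),\qquad c(\hat e_j)\le c(e_j)\ \ (p\nmid j),\qquad c(e_j)\le c(\hat e_{j+1})\ \ (n\text{ odd}).
\]
It follows that $c(e_j)/j$ and $c(\hat e_j)/j$ tend to $A_*$. A carrier $\gamma$ of $v$ satisfies
\[
\rho(\gamma)c(v)-(n-1)\le\deg v\le\rho(\gamma)c(v)+n .
\]
There are finitely many families, so $A_*>0$ and $\rho(\gamma)=(n-1)/A_*$ for large $j$. The same inequalities now give the estimates for $c(e_j)$ and $c(\hat e_j)$, together with $c(\hat e_j)\ge(j-1)A_*$. For even $n$ we have $j'=j+2$, and hence $c(e_j)\le c(\hat e_{j'})$.
\end{proof}

Let $\cS$ be the union of the action spectrum and $A_*\N$. Choose $t_p$ so large that $I^{t_p}$ contains the classes to which Lemma~\ref{lem:res} does not apply, and that the corresponding numbers $jA_*$ are below $t_p$. If there is only one family, take $t_p=0$. For $t\notin\cS$ put
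\[
\ell(t)=\#\{j\in\J: jA_*<t\},\qquad \eta(t)=\dim I^t-1-2\ell(t).
\]
The function $\eta$ is bounded. Let $\sigma(t)\in\{0,1\}$ be its parity, and put $G=f+\sigma$.

Call $t\notin\cS$ \emph{tame} if $t\ge t_p$ and the distance from $t$ to $pA_*\Z$ exceeds $2A_*$. In that case every $j$ with $|jA_*-t|\le2A_*$ is prime to $p$. By Lemma~\ref{lem:res}, $I^t$ is then spanned by an initial segment of the list
\begin{equation}\label{eq:list}
e_0,\ \hat e_1,\ e_1,\ \dots,\ \hat e_j,\ e_j,\ \hat e_{j'},\ e_{j'},\ \dots
\end{equation}
The segment ends with an unpaired class $\hat e_j$ exactly when $\sigma(t)=1$. Since $\Delta$ cancels the pairs with $p\nmid j$,
\begin{equation}\label{eq:HI}
\dim H(I^t,\Delta)=1+2\ell(t/p)+\sigma(t)\qquad\text{for tame }t.
\end{equation}

\subsection{The Smith inequality}

\begin{pro}\label{pro:smith}
Let $-\infty\le a<b<\infty$, with $pa$ and $pb$ outside the action spectrum. Then $\dim V^{(a,b)}\le\dim H(V^{(pa,pb)},\Delta)$.
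\end{pro}

\begin{proof}
By \cite[Theorem~1]{SZ21}, the $\Z_p$-Tate Floer cohomology of $pH$ in the window $(pa,pb)$ is the Floer cohomology of $H$ in $(a,b)$, tensored with $\F_p((u))\langle\theta\rangle$. As in \cite{CGG24}, we apply this to Hamiltonians $H$ computing $V^{(a,b)}$. Thus the $\Z_p$-equivariant homology in the window $(pa,pb)$ has total dimension $2\dim V^{(a,b)}$ in any two consecutive large degrees.

The $\Z_p$-equivariant complex is defined by a family of Floer data over $S^\infty/\Z_p$, and we take this family to be pulled back from $\mathbb{CP}^\infty$. The Gysin sequence of the circle bundle $S^\infty/\Z_p\to\mathbb{CP}^\infty$ then gives, in this window,
\[
\dim\SH^{\Z_p}_m\le\dim\SH^{S^1}_m+\dim\SH^{S^1}_{m-1}.
\]
There is a spectral sequence converging to $\SH^{S^1}$, with $E^2=V^{(pa,pb)}\otimes H_*(\mathbb{CP}^\infty)$ and $d^2$ induced by $\Delta$ \cite{BO13,BO17}. For large $m$, its $E^3$-page has total dimension $\dim H(V^{(pa,pb)},\Delta)$ in the degrees $m$ and $m-1$.
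\end{proof}

\begin{lem}\label{lem:smith}
If $pa$ is tame, then
\begin{equation}\label{eq:sm1}
f(a)+\eta(a)\le G(pa).
\end{equation}
In the case of equality, $\Delta V^{pa}\to\Delta I^{pa}$ is an isomorphism, and in particular $\Delta K^{pa}=0$. If $pb$ is also tame and $b>a+C+4A_*$, then
\begin{equation}\label{eq:sm2}
f(a)-\eta(a)+f(b)+\eta(b)\le G(pa)+G(pb).
\end{equation}
\end{lem}

\begin{proof}
We have $\dim V^a=f(a)+\eta(a)+1+2\ell(a)$ and
\[
\dim H(V^{pa},\Delta)\le f(pa)+\dim H(I^{pa},\Delta).
\]
So \eqref{eq:sm1} follows from \eqref{eq:HI} and Proposition~\ref{pro:smith}. Equality forces $\Delta$ to have the same rank on $V^{pa}$ and $I^{pa}$. The surjection $\Delta V^{pa}\to\Delta I^{pa}$ is then injective.

By Proposition~\ref{pro:bars}, $V^{(a,b)}$ has a $\Delta$-invariant filtration with quotients $K^b$, $I^b/I^a$ and a shift of $K^a$. The same holds for the window $(pa,pb)$, where
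\[
\dim H(I^{pb}/I^{pa},\Delta)=2\ell(b)-2\ell(a)+\sigma(pa)+\sigma(pb).
\]
Proposition~\ref{pro:smith} now gives \eqref{eq:sm2}.
\end{proof}

The next lemma is needed only in the last step of the proof of Theorem~\ref{thm:mult}.

\begin{lem}\label{lem:unit}
For every $t>0$ outside the action spectrum, $H(V^t,\Delta)$ is non-zero in some degree in $[n,\,p(n-1)+1]$.
\end{lem}

\begin{proof}
For $0<t\le\infty$ consider the Gysin sequence
\[
V^t_j\xrightarrow{\ \iota\ }\SH^{S^1,t}_j\xrightarrow{\ U\ }\SH^{S^1,t}_{j-2}\xrightarrow{\ \partial\ }V^t_{j-1},\qquad \Delta=\partial\iota .
\]
Let $w_k\in\SH^{S^1,t}_{n+2k}$ be the image of the constant class $[S^n]\otimes[\mathbb{CP}^k]$, so that $Uw_{k+1}=w_k$. If $w_k$ is the first non-zero one, then $w_k=\iota v$ for some $v$. We have $\Delta v=\partial Uw_{k+1}=0$, and $v\notin\operatorname{im}\Delta$ since $\iota\partial=0$. Hence $H(V^t,\Delta)\ne0$ in degree $n+2k$. It remains to show that $w_k\ne0$ when $t=\infty$ and $n+2k=p(n-1)+1$.

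For $t=\infty$ the equivariant homology is $H^{S^1}_*(\Lambda S^n)$, with $w_k$ represented by constant loops \cite{V96}. Let $\omega$ generate $H^n(S^n)$. Pull back its total Steenrod power from $H^{pn}_{\Z_p}((S^n)^p)$ by evaluating loops at $p$ equally spaced times. On the constant loops this class restricts to a non-zero multiple of $u^{(p-1)n/2}\omega$. For an $S^1$-space, $H^*_{\Z_p}$ is naturally a free module over $H^*_{S^1}$ on $1$ and $\theta$. Therefore $w_k\ne0$ for $n+2k=pn$.

The first non-zero $w_k$ thus has degree at most $pn$. This degree is at least $n$, has the parity of $n$, and lies in the support of $H(V^\infty,\Delta)$. So it equals $jp(n-1)+1$ for some $j\ge1$, and necessarily $j=1$.
\end{proof}

\section{Index iteration and exact Morse relations}

\subsection{Common index jumps}
There are finitely many families. We fix an infinite set of primes for which Lemma~\ref{lem:res} gives the same $\rho_*$. This fixes $A_*$ and $\cS$.

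We call $T>0$ an \emph{$\varepsilon$-recurrence time} if there are $m_*,m_1,\dots,m_r\in L\N$ such that
\[
|m_*A_*-T|<\varepsilon,\qquad |m_iA_i-T|<\varepsilon,\qquad \operatorname{dist}(m_i\vartheta,\Z)<\varepsilon
\]
for every $i$ and every eigenvalue $e^{2\pi\sqrt{-1}\vartheta}$, $\vartheta\in\mathbb R$, of $d\varphi_i$. These conditions ask a one-parameter subgroup of a torus to return near the identity. This has three consequences.
\begin{itemize}
\item[(R1)] The $\varepsilon$-recurrence times form a relatively dense set.
\item[(R2)] Every $\varepsilon$-recurrence time has an \emph{opposite} one, at which all the above errors are negated, up to any prescribed precision. In particular, all strict inequalities between the numbers $m_iA_i$ are reversed.
\item[(R3)] For each sign, $(p\pm1)A_*$ is an $\varepsilon$-recurrence time for infinitely many primes $p$. Indeed, the shifted primes $p-1$, and likewise $p+1$, form a set of recurrence \cite{KM78}.
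\end{itemize}

Put $\kappa(\gamma)=\mu_-(\gamma)+S^+_\gamma(1)$, where $S^+_\gamma(1)\ge0$ is the splitting number at $1$ of the linearized return map. Then $\kappa(\gamma)\ge\mu_-(\gamma)\ge n-1$, and $\kappa(\gamma)=\mu_-(\gamma)$ if $\gamma$ is non-degenerate.

The next statement is the common index jump theorem \cite{LZ02,DLW16}; see also \cite[Theorem~5.2]{GG20}. It results from inserting $m_i\pm k$ in the iteration formula \cite[Theorem~8.3.1]{L02}.

\begin{pro}\label{pro:jump}
Given $b>0$, let $\varepsilon$ be small enough and let $T>2b$ be an $\varepsilon$-recurrence time. For each family there is an even integer $N_\rho=\rho T+O(\varepsilon)$, with $N_{\rho_*}=m_*(n-1)$, such that the following holds. If $\gamma=\gamma_i^k$ lies in the family $\rho$ and $\A(\gamma)\le b$, then $\gamma^\pm=\gamma_i^{m_i\pm k}$ satisfy
\begin{gather*}
\mu_-(\gamma^+)=N_\rho+\mu_-(\gamma),\qquad \mu_-(\gamma^-)=N_\rho+\mu_-(\gamma)-2\kappa(\gamma),\\
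\mu_+(\gamma^-)\le N_\rho-\mu_-(\gamma)+n-1 .
\end{gather*}
The parity of $\mu_-(\gamma_i^{m_i})$ does not depend on $T$. If $\gamma_i^{m_i}$ is non-degenerate, then $\mu_-(\gamma_i^{m_i})-N_\rho$ changes sign at an opposite time.
\end{pro}

We always take $b$ so large that $\rho b\ge10n$ for all families. Then \eqref{eq:dev} covers the remaining iterates, and dynamical convexity gives
\begin{equation}\label{eq:sep}
\mu_-(\gamma_i^m)\ge N_\rho+n-1\quad(m>m_i),\qquad \mu_+(\gamma_i^m)\le N_\rho\quad(m<m_i).
\end{equation}
By Lemma~\ref{lem:per},
\begin{equation}\label{eq:mirror}
E(\gamma^+)=x^{N_\rho}E(\gamma),\qquad E(\gamma^-)=x^{N_\rho-2\kappa(\gamma)}E(\gamma).
\end{equation}

For small $\varepsilon$, two commensurable numbers among $A_*,A_1,\dots,A_r$ have the same multiple near $T$. Hence each level $a\in\cS$ with $a\le b$ gives exactly one level $a^\pm\in\cS$ within $\varepsilon$ of $T\pm a$.

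\subsection{Proof of Theorem~\ref{thm:morse}}\label{sec:morse}
Fix a large $b\notin\cS$. Choose $\delta>0$ so that distinct points of $(\cS\cup\{0\})\cap[0,2b]$ are at least $3\delta$ apart. Choose $\varepsilon<\delta/2$ so that Proposition~\ref{pro:jump} holds with $2b$ in place of $b$. By (R1), there is $B$ such that every interval of length $B$ in $(0,\infty)$ contains $[T,T+b]$ for some recurrence time $T>4b$. Take a prime $p>p_0$ from our set with $p\delta>3\max\{B,2A_*\}$.

Call an interval \emph{free} if it has length at least $\delta$, lies in $[t_p,\infty)$ and misses $\cS$. The functions $f$ and $\eta$ are constant on a free interval. Call it \emph{good} if it equals $(T+\delta,T+2\delta)$ for a recurrence time $T>4b$.

For a free interval $J$, let $J^*$ be $p$ times the middle third of $J$. Then $J^*$ contains a good interval, and all its points outside $\cS$ are tame. Moreover, an iterate $\gamma_i^k$ with action in $J^*$ has $p\nmid k$.

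\begin{step}
The Smith inequality is an equality on a long interval.
\end{step}

On a good interval we have $\eta\ge0$. Indeed, the classes $e_j,\hat e_j$ with $j\le m_*$ have degree at most $N_{\rho_*}+1$. By \eqref{eq:sep}, they cannot be carried by an orbit of larger action.

Let $g$ be the maximum of $f+\eta$ over the good intervals. At a tame point of a good interval,
\[
G\le f+\eta\le g .
\]
If a good interval $J$ attains the maximum, then \eqref{eq:sm1} gives $G\ge g$ on $J^*\setminus\cS$. So the good intervals inside $J^*$ attain it too. Thus the maximum is attained arbitrarily far out.

We claim that
\begin{equation}\label{eq:upper}
f+|\eta|\le g\qquad\text{on every free interval }J.
\end{equation}
Choose $a$ in the middle third of $J$ so that $pa$ lies in a good interval. Then $f(a)+\eta(a)\le g$ by \eqref{eq:sm1}. Choose $a'$ in the same way in a distant good interval attaining the maximum. Applying \eqref{eq:sm2} to $a$ and $a'$ gives $f(a)-\eta(a)+g\le2g$. This proves \eqref{eq:upper}.

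Now take a very distant good interval $J$ attaining the maximum, and a recurrence time $T$ with $[T,T+b]\subset J^*$. Every $t\in(T+\delta,T+b)\setminus\cS$ lies in a free interval, so
\[
g\le f(t)+\sigma(t)\le f(t)+|\eta(t)|\le g .
\]
Hence, for these $t$,
\begin{equation}\label{eq:sat}
f+\sigma=g,\qquad |\eta|=\sigma\le1,\qquad \Delta V^t\cong\Delta I^t,\qquad \Delta K^t=0 .
\end{equation}

\begin{step}
Crossing a level $a\in\cS\cap(T+\delta,T+b)$.
\end{step}

Let $\cL=V^{(a-,a+)}$ and $E=\sum_{\A(\gamma)=a}E(\gamma)$. By Proposition~\ref{pro:local}(ii) and Lemma~\ref{lem:per}, $\ch\cL=(1+x)E$, and $\ker\Delta=\Delta\cL$ has character $xE$.

Let $R$ be the image of $V^{a+}\to\cL$. The connecting map embeds $\cL/R$ in $K^{a-}$, on which $\Delta$ vanishes. Therefore $\Delta\cL\subset R$. Put $E'=\ch(R/\Delta\cL)=x^{-1}\ch(\Delta R)$. Exactness gives
\begin{equation}\label{eq:cross}
\ch V^{a+}-\ch V^{a-}=xE+E'-x^{-1}(E-E'),\qquad x^{-1}(E-E')\le\ch K^{a-}.
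\end{equation}

Next we identify $E'$. Put $X_t=\sum x^{j(n-1)}$, summed over the $j\in\J$ with $e_j\in I^t$. By \eqref{eq:sat}, $\dim V^t=g+1+2X_t(1)$. Setting $x=1$ in \eqref{eq:cross} shows that $E'$ and $X_{a+}-X_{a-}$ have the same value at $1$.

The surjection $\Delta V^{a+}\to\Delta R$ kills the image of $\Delta V^{a-}$. By \eqref{eq:sat} it factors through $\Delta I^{a+}/\Delta I^{a-}$. This space has character $x(X_{a+}-X_{a-})$, since the subscripts involved are prime to $p$. The dimensions agree, so
\[
E'=X_{a+}-X_{a-}.
\]

Define
\begin{align*}
Y_t&=\sum_{j\in\J,\ jA_*<t}x^{j(n-1)}-X_t,\\
P_t&=\ch V^t-1-(1+x)X_t-(x-x^{-1})Y_t .
\end{align*}
Since $I^t$ is an initial segment of \eqref{eq:list} and $|\eta|\le1$, there are three cases.
\begin{itemize}
\item If $\eta=0$, then $Y_t=0$ and $P_t=\ch K^t$.
\item If $\eta=1$, with $\hat e_j$ unpaired, then $Y_t=0$ and $P_t=\ch K^t+x^{j(n-1)+1}$.
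\item If $\eta=-1$, with $\hat e_j$ unpaired, then $Y_t=x^{j(n-1)}$ and $P_t=\ch K^t+x^{-1}Y_t$.
\end{itemize}
In all cases $Y_t\ge0$, $P_t\ge\ch K^t+x^{-1}Y_t\ge0$ and $P_t(1)=g$. The Euler characteristic of $V^t$ gives $P_t(-1)=(-1)^n$.

Let $Z=x^{j(n-1)}$ if $a=jA_*$ with $j\in\J$, and $Z=0$ otherwise. Then $Y_{a+}-Y_{a-}=Z-E'$, and \eqref{eq:cross} becomes
\begin{equation}\label{eq:rec}
P_{a+}-P_{a-}=(x-x^{-1})(E-Z).
\end{equation}
Moreover,
\begin{equation}\label{eq:one}
x^{-1}(E-Z)=x^{-1}(E-E')+x^{-1}(Y_{a-}-Y_{a+})\le P_{a-}.
\end{equation}

\begin{step}
Separating the families.
\end{step}

Consider a finite bar containing $t$. Its two ends come from orbits whose actions differ by at most $C$ and whose degrees differ by one. As $T$ is very large, these orbits lie in the same family $\rho$. By \eqref{eq:dev}, the degree of the bar is in $[\rho t-n,\rho t+n]$. The additional monomial of $P_t$ for $\eta=\pm1$ satisfies the same estimate with $\rho=\rho_*$; use the carrier of $\hat e_j$ if $\eta=1$ and that of $e_j$ if $\eta=-1$.

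These degree ranges are far apart for different families. So $P_t$, \eqref{eq:rec} and \eqref{eq:one} split according to the families.

Multiply the part belonging to $\rho$ by $x^{-N_\rho}$, and replace each level $a^+$ by $a$. By \eqref{eq:mirror}, we get polynomials $\widetilde P^\rho_t$, $0<t<b$, which jump by $(x-x^{-1})D^\rho_a$. They satisfy (ii) and (iii), and (i) up to an error $O(\varepsilon)$ in the range of exponents. Summing the jumps between $t$ and $b$ shows that $\widetilde P^\rho_t$ agrees with the series $P^\rho_t$ in all degrees below $\rho b-n-2$. Since $b$ is arbitrarily large and $\varepsilon$ arbitrarily small, the theorem follows.\qed

\begin{rem}\label{rem:single}
Suppose that there is only one family. Then $\rho_*$ does not depend on $p$, $t_p=0$, and $g$ is the number of particles. So for each $\delta>0$ and \emph{every} sufficiently large prime $p$, inequality \eqref{eq:upper} holds on all intervals of length $\delta$ in $(0,\infty)\setminus\cS$.
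\end{rem}

\section{Multiplicity of closed Reeb orbits}\label{sec:mult}
\setcounter{step}{0}

\subsection{Particles at a common index jump}
Fix $b,\delta,\varepsilon$ as in Section~\ref{sec:morse}, and a large recurrence time $T$. Near $T$, we measure degrees in the family $\rho$ from $N_\rho$. Let $P_-$ and $P_+$ be the configurations of particles at $T-\delta$ and $T+\delta$. Between them lie only the \emph{central levels} $m_iA_i$ and $m_*A_*$, and each simple orbit contributes to exactly one of these. A backward move at a central level can only go from degree $1$ to degree $-1$.

A \emph{class} of $\gamma$ is a monomial of $E(\gamma)$. Classes of the parity of $n-1$ and particles of the parity of $n$ are called \emph{principal}, and the others \emph{secondary}. Only principal particles can move backward. By Lemma~\ref{lem:per} and Proposition~\ref{pro:jump}, changing $T$ multiplies $E(\gamma_i^{m_i})$ by an even power of $x$.

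We call $\gamma_i$ a \emph{top orbit} at $T$ if $\gamma_i^{m_i}$ has a class of degree $n-1$. By \eqref{eq:dev} this degree is $\mu_+(\gamma_i^{m_i})$. So a top orbit is elliptic, and by the endpoint property $\gamma_i^{m_i}$ has exactly one class, which is principal.

\begin{claim}\label{cl:start}
All particles of $P_-$ have degree at most $1$. The configuration $P_+$ equals the initial one $P_{0+}$, and its particles have degree $n-2$, $n-1$ or $n$. There is a top orbit. If there is no secondary particle, then there is exactly one particle, and its degree in $P_+$ is $n$.
\end{claim}

\begin{proof}
By \eqref{eq:sep}, all classes before the central levels have degree at most $0$. This gives the first statement. The equality $P_+=P_{0+}$ follows from \eqref{eq:mirror} and the definition of $P^\rho_t$. The degrees are at least $n-2$ by dynamical convexity, and at most $n$ by Theorem~\ref{thm:morse}(i).

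Let $n_j$ be the total number of particles of degree $j$ in $P_{0+}$, and let $c_j$ be the total number of classes of degree $j$. Then $n_{n-2}=c_{n-1}-1$ and $n_{n-1}=c_n$. The rational positive equivariant symplectic homology of $W$ has dimension $1$ in degree $n-1$ and vanishes in degree $n$. Hence the Morse inequality reads $c_n-c_{n-1}\ge-1$; see \cite[Section~3]{DQX26}. Thus $n_{n-1}\ge n_{n-2}$, and Theorem~\ref{thm:morse}(iii) gives
\[
n_n=1+n_{n-1}-n_{n-2}\ge1 .
\]
A particle of degree $n$ in $P_+$ must have been moved there at a central level, by a top orbit. Finally, $n_{n-1}=0$ forces $n_{n-2}=0$ and $n_n=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mult}}

\begin{step}\label{st:many}
If there is a secondary particle, then $r\ge\kappa(\gamma)+1\ge n$ for some closed orbit $\gamma$ with a class of degree $n$.
\end{step}

Work in a family containing a secondary particle. All its secondary particles start in degree $n-1$. Let $s$ be the first level at which this family has a secondary class. Theorem~\ref{thm:morse}(i) shows that $s$ exists and $s<b$. By Theorem~\ref{thm:morse}(ii), this class has degree $n$. Let $\gamma$ be its orbit and put $\kappa=\kappa(\gamma)$.

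By \eqref{eq:mirror}, $s^-$ is the last level before the central ones with a secondary class in this family, and $\gamma^-$ has a class of degree $n-2\kappa$. So $P_-$ has a secondary particle of degree $n+1-2\kappa$. The lowest secondary degree rises by at most two at each level and must reach $n-1$. Therefore at least $\kappa-1$ central levels carry secondary classes. They belong to distinct simple orbits, none of which is a top orbit.

Suppose that $r\le\kappa$. Then there are exactly $\kappa-1$ such orbits $\beta_1,\dots,\beta_{\kappa-1}$, listed by increasing central level. There is one further orbit $\tau$, and it is the top orbit at every recurrence time.

The lowest secondary degree must start at $n+1-2\kappa$ and rise at each of the $\kappa-1$ levels. Hence the lowest secondary class of the central iterate of $\beta_l$ has degree $n-2\kappa+2l$. At an opposite time $\beta_l$ is in position $\kappa-l$, so this degree becomes $n-2l$. Passing to the opposite time therefore shifts all classes of this iterate by $2\kappa-4l$.

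Just before the level of $\tau$ there is a particle of degree $n-2\ge2$. By Claim~\ref{cl:start}, it was put there at an earlier central level, by a class of degree $n-3$ of some $\beta_l$. At the opposite time this class has degree $n-3+2\kappa-4l$. Since $\beta_l$ is never a top orbit, this is at most $n-3$. Thus $l\ge\kappa/2$.

So at least $\kappa/2$ of the orbits $\beta_l$ strictly precede $\tau$. Applying this at the opposite time shows that at least $\kappa/2$ of them strictly follow $\tau$. This is impossible, as there are only $\kappa-1$ of them.

\begin{step}\label{st:one}
If there is no secondary particle, then $r\ge n-2$. If moreover $r<n$, then orbits of types \textup{(a)} and \textup{(b)} exist.
\end{step}

By Claim~\ref{cl:start} there is a single particle. Let $\rho$ be its family and write $D_a=D^\rho_a$. If the particle has degree $d$ just before $a$, then $D_a$ is $0$, $x^{d+1}$ or $-x^{d-1}$, and the particle moves by $2D_a(1)$.

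Let $h$ be the sum of $D_a(1)$ over the central levels. It does not depend on $T$, and the particle has degree $n-2h$ in $P_-$. At least $h$ central levels move the particle forward, so the family $\rho$ contains at least $h$ simple orbits.

Let $s$ be the first level with $D_s\ne0$. As before, $s<b$. By \eqref{eq:mirror} we have $D_{a^-}(1)=D_a(1)$. Hence the particle has degree $n-2h$ from $s^-$ up to the central levels. Theorem~\ref{thm:morse}(i) gives
\begin{equation}\label{eq:sbound}
2h\ge\rho s-O(\varepsilon).
\end{equation}
There are four cases.
\begin{itemize}
\item[(1)] $D_s=-x^{n-1}$. Then $s=A_*$ and $D_{s^-}=-x^{1-n}$, so $h=n$.
\item[(2)] $D_s=x^{n+1}$, and no term is subtracted in the definition of $D_s$. Then $D_s=E(\gamma)$ for some $\gamma$, and $D_{s^-}=x^{n+1-2\kappa(\gamma)}$. So $h=\kappa(\gamma)-1\ge n-2$.
\item[(3)] $D_s=x^{n+1}$, $\rho=\rho_*$ and $s=A_*$. The classes at $s$ have degrees $n-1$ and $n+1$. Those at $s^-$ then have degree at most $3-n$, so $h\ge n-2$.
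\item[(4)] $D_s=x^{n+1}$, $\rho=\rho_*$ and $s=jA_*$ with $2\le j\in\J$. Then $h\ge n-1$ by \eqref{eq:sbound}.
\end{itemize}
Thus $r\ge h\ge n-2$.

Now let $r<n$, so that $h<n$. If the central iterate of a top orbit were non-degenerate, it would have a class of degree $1-n$ at an opposite time. The particle would then have degree $-n$ at a central level, which forces $h\ge n$. So this iterate is of type (b).

Suppose that $D^{\rho_*}_{A_*}$ contains the term $-x^{n-1}$. Then $\rho=\rho_*$, and the particle has degree $n$ just before $A_*$. No backward move occurs before $A_*$, so we are in case (1), contrary to $h<n$. Hence the subtracted term is cancelled by an orbit $\gamma_0$ of action $A_*$ in the family $\rho_*$, with a class of degree $n-1$. Then $\hat\mu(\gamma_0)=n-1$, and $\mu_-(\gamma_0)=n-1$ by dynamical convexity. So $\gamma_0$ is of type (a). The endpoint property gives $E(\gamma_0)=x^{n-1}$.

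\begin{step}
The value $r=n-2$ does not occur.
\end{step}

Suppose that $r=n-2$. We are then in the situation of Step~\ref{st:one}, with $h=n-2$. All orbits lie in one family, and their central levels are distinct. So $A_1,\dots,A_r$ are pairwise incommensurable, and $\gamma_0$ is the only orbit of action $A_*$. It follows that $D_{A_*}=0$ and $s\ne A_*$. By \eqref{eq:sbound}, $s<2A_*$.

Use (R3) to choose a large prime $p$, a recurrence time $T$ and a level $a$ as follows:
\[
T=(p-1)A_*,\ a=s^+\quad\text{if }s<A_*;\qquad T=(p+1)A_*,\ a=s^-\quad\text{if }s>A_* .
\]
We return to absolute degrees and put $d=p(n-1)+1$. In both cases
\[
(p-1)A_*<a<pA_*,\qquad D_a=x^{d+1}.
\]
For large $p$, the spectrum misses $((1-\frac1p)A_*,A_*)$. So every iterate with action in $((p-1)A_*,pA_*)$ has multiplicity prime to $p$.

We work over $\F_p$, and let $t$ be slightly larger than $a$. By Remark~\ref{rem:single}, $f+|\eta|\le1$ on both sides of $a$.

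The local homology at the level $a$ has a basis $v,\Delta v$, in degrees $d+1$ and $d+2$. If the connecting map were non-zero on $\Delta v$, it would also be non-zero on $v$, giving $f(a-)\ge2$. Hence $V^t_{d+2}\ne0$. On the other hand $V^\infty_{d+2}=0$; for $n=4$ this uses $p+1\notin\J$. Therefore $K^t$ is one-dimensional, it lies in degree $d+2$, and $\eta(t)=0$.

Next we show that $e_j\in I^t$ for all $j<p$. By Lemma~\ref{lem:res}, $c(e_j)\le pA_*$. The classes at the levels in $(t,pA_*)$ move the particle forward, so they have degree greater than $d+1$. The corresponding orbits cannot carry $e_j$.

The only orbit at the level $pA_*$ is $\gamma_0^p$. By Lemma~\ref{lem:per} over $\Q$, we have $E(\gamma_0^p)=x^{\mu_-(\gamma_0^p)}$. Then $D_{pA_*}(1)=0$, so $D_{pA_*}=0$ and $\mu_-(\gamma_0^p)=p(n-1)$. By Proposition~\ref{pro:local}(i), this orbit cannot carry $e_j$ either.

Thus $I^t$ contains $e_0$ and all $e_j,\hat e_j$ with $j<p$. As $\eta(t)=0$, these classes span $I^t$. Consequently $H(V^t,\Delta)$ is supported in the degrees $0$ and $d+2$. This contradicts Lemma~\ref{lem:unit}, and Theorem~\ref{thm:mult} is proved.\qed

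\subsection{Proof of Theorem~\ref{thm:sharp}}
Suppose first that there is a secondary particle. The orbit $\gamma$ of Step~\ref{st:many} has $\mu_-(\gamma)\le n$, so it is non-degenerate. Then $\kappa(\gamma)=n$ and $r\ge n+1$.

Otherwise there is a single particle, and we show that $h\ge n$ in each case of Step~\ref{st:one}. In case (1) this is already known. In case (2), $\gamma$ has a class of degree $n+1$, so by hypothesis $\mu_-(\gamma)=n+1$, whether or not $\gamma$ is degenerate. Hence $h=\kappa(\gamma)-1\ge n$. In cases (3) and (4), the orbits of the family at the level $s$ have integer mean index and are therefore non-degenerate. By \eqref{eq:mirror}, their degrees change sign at $s^-$. So $D_{s^-}=x^{-n-1}$ and $h=n$.

Thus $r\ge n$, which proves the theorem for even $n$.

Let $n$ be odd and suppose that $r=n$. Then all orbits lie in one family and have distinct central levels, and $D_a(1)=1$ at each of these. Since $h\ge n$, no central level moves the particle backward. But $m_*\in\J$, so a term is subtracted at the level $m_*A_*$. This level must therefore equal some $m_iA_i$, and $\gamma_i^{m_i}$ must have two classes. This orbit is degenerate and has the integer mean index $m_*(n-1)$, contrary to the hypothesis. Hence $r\ge n+1$.\qed

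\end{document}
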